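\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\hdim}{\dim_{\mathrm H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inj}{\operatorname{inj}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{prob}[lem]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hausdorff measure and Dirichlet non-improvable points]{Hausdorff measure of sets of Dirichlet non-improvable points: matrices, fractals and curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be a non-increasing function such that $t\psi(t)$ increases to $1$, and let $D(\psi)$ be the set of real $m\times n$ matrices for which $1/t$ can be replaced by $\psi(t)$ in Dirichlet's theorem. We prove a zero-full law for the Hausdorff $f$-measure of $D(\psi)^c$, for all $m$, $n$ and all weights. The same law holds on irreducible self-similar sets with the open set condition, and on curved planar arcs. It applies to dimension functions $f$ within a fixed power of the ambient one, and its criterion is a single explicit series. Some such restriction on $f$ is necessary: on the Veronese curve of any degree we prove that the $s$-dimensional measure obeys a different zero-infinity law when $s$ is small.
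\end{abstract}

\maketitle

\section{Introduction}

\noindent Dirichlet's theorem provides a good rational approximation to a real matrix at every scale. For almost every matrix its constant cannot be lowered. One may still lower it by an amount that tends to zero with the scale, and ask how many matrices resist. This paper is about the Hausdorff measure of those that do.

We first fix notation. We write $a\ll b$ or $a=O(b)$ if $|a|\le Cb$ for a constant $C$, and $a\asymp b$ if $a\ll b\ll a$. Vectors and matrices carry the supremum norm. Hausdorff dimension and $s$-dimensional Hausdorff measure are denoted by $\hdim$ and $\HH^s$. A number is \emph{dyadic} if it is an integer power of $2$.

\subsection{Improving Dirichlet's theorem in higher dimensions}

Fix positive weights $\alpha_1\ge\dots\ge\alpha_m$ and $\beta_1\le\dots\le\beta_n$ with $\sum\alpha_i=\sum\beta_k=1$. The classical case is that of \emph{equal weights}, $\alpha_i=1/m$ and $\beta_k=1/n$. Put
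\[
d=m+n,\qquad a=\alpha_1+\beta_n,\qquad \kappa=\frac{d^2+d-4}2,\qquad \lambda=\frac{d(d-1)}2 .
\]

\begin{thm}[Dirichlet, Minkowski]
For every real $m\times n$ matrix $A$ and every $t>1$ there are $p\in\Z^m$ and $q\in\Z^n\smallsetminus\{0\}$ with $|(Aq-p)_i|\le t^{-\alpha_i}$ and $|q_k|<t^{\beta_k}$ for all $i,k$.
\end{thm}

Let $\psi:[t_0,\infty)\to\R_+$ be non-increasing with $t\psi(t)<1$. Let $D(\psi)$ be the set of $A$ for which the system
\begin{equation}\label{system}
|(Aq-p)_i|<\psi(t)^{\alpha_i}\quad(1\le i\le m),\qquad |q_k|<t^{\beta_k}\quad(1\le k\le n)
\end{equation}
has an integer solution with $q\ne0$ for all large $t$. The elements of $D(\psi)^c$ are \emph{$\psi$-Dirichlet non-improvable}. Throughout we assume that
\[
\Psi(t):=\frac{t\psi(t)}{1-t\psi(t)}
\]
is non-decreasing and unbounded.

The Lebesgue measure of $D(\psi)^c$ was determined by Kleinbock \& Wadleigh \cite{KW} for $d=2$. For general $d$ this was done by Kleinbock, Str\"ombergsson \& Yu \cite{KSY} under an extra hypothesis, which Str\"ombergsson \& Yu \cite{SY} recently removed.

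\begin{thm}[\cite{KW,KSY,SY}]\label{Leb}
For continuous $\psi$, the set $D(\psi)^c$ has zero or full Lebesgue measure according as
\[
\sum_t\frac{(\log\Psi(t))^{\lambda}}{t\,\Psi(t)^{\kappa}}
\]
converges or diverges.
\end{thm}

In dimension one, Hussain, Kleinbock, Wadleigh \& Wang measured the resulting null sets.

\begin{thm}[\cite{HKWW}]\label{HKWW}
Let $m=n=1$ and $0<s<1$. Then $\HH^s(D(\psi)^c)$ is $0$ or $\infty$ according as $\sum_t t\,(t^2\Psi(t))^{-s}$ converges or diverges.
\end{thm}

They raised two further problems. One was to treat dimension functions such as $\rho\log(1/\rho)$, which fall between these two theorems. In dimension one this was done by Bos, Hussain \& Simmons \cite{BHS}. The other was to pass to higher dimensions, where continued fractions are unavailable. The Hausdorff measure laws of \cite{KK,BS,He2} hold in higher dimensions, but concern the inhomogeneous problem, which transference reduces to ordinary approximation.

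There is also a long line of work on non-improvability inside a given set. It begins with Davenport \& Schmidt \cite{DS70} on the parabola, and includes Baker \cite{Ba} on planar curves, Shah \cite{Sh} on analytic curves, and Simmons \& Weiss \cite{SW} on self-similar sets. Those papers deal with $\psi(t)=c/t$ and with almost every point.

We treat these questions together. Let $S$ be one of the following sets, and let $\delta=\hdim S$.
\begin{itemize}
\item[(a)] The cube $[0,1]^{mn}$, with arbitrary $m$, $n$ and weights.
\item[(b)] A self-similar set of column or row vectors, with equal weights. We assume that its finitely many contracting similarities satisfy the open set condition and have no common invariant proper affine subspace.
\item[(c)] A compact smooth arc in $\R^2$ with nowhere vanishing curvature, viewed as a set of columns or rows, with equal weights.
\end{itemize}

\begin{thm}\label{smeasure}
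For each such $S$ there is $\eta>0$ such that, for all $\psi$ and all $s\in[\delta-\eta,\delta)$,
\[
\HH^s\big(D(\psi)^c\cap S\big)=
\begin{cases}
0&\text{if }\ \displaystyle\sum_t\frac{(\log\Psi(t))^{\lambda-1}}{t\,\Psi(t)^\kappa}\big(t^a\Psi(t)\big)^{\delta-s}<\infty,\\[3ex]
\infty&\text{if }\ \displaystyle\sum_t\frac{(\log\Psi(t))^{\lambda-1}}{t\,\Psi(t)^\kappa}\big(t^a\Psi(t)\big)^{\delta-s}=\infty.
\end{cases}
\]
\end{thm}

It follows that
\begin{equation}\label{dim}
\hdim\big(D(\psi)^c\cap S\big)=\delta-\frac{\kappa\tau}{a+\tau},\qquad\text{where }\ \tau=\liminf_{t\to\infty}\frac{\log\Psi(t)}{\log t},
\end{equation}
whenever the right side exceeds $\delta-\eta$. For small $\tau$ this gives $\frac{\log2}{\log3}-\frac{\tau}{2+\tau}$ on the middle-third Cantor set, and $\frac{3-6\tau}{3+2\tau}$ on an arc of the parabola.

\begin{rem}
Putting $s=\delta$ in this series does not give the series of Theorem \ref{Leb}: one factor $\log\Psi$ is missing. Near a point at which \eqref{system} is insoluble, the set of such points can have any width between $t^{-a}/\Psi(t)$ and $t^{-a}$. About $\log\Psi(t)$ dyadic widths contribute to Lebesgue measure, but only the smallest ones matter for $\HH^s$.
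\end{rem}

Our main result describes the transition. Call a dimension function $f$ \emph{$\eta$-close to $\delta$} if, with $h(\rho)=f(\rho)/\rho^\delta$,
\begin{equation}\label{close}
h(\rho)\ \text{ is non-increasing and }\ \rho^\eta h(\rho)\ \text{ is non-decreasing for small }\rho .
\end{equation}

\begin{thm}\label{main}
For each $S$ as above there is $\eta>0$ with the following property. Let $f$ be $\eta$-close to $\delta$, and consider the series
\begin{equation}\label{series}
\sum_t\frac{(\log\Psi(t))^{\lambda-1}}{t\,\Psi(t)^\kappa}\int_{1/\Psi(t)}^1h\Big(\frac z{t^a}\Big)\frac{dz}z .
\end{equation}
Then
\[
\HH^f\big(D(\psi)^c\cap S\big)=
\begin{cases}
0&\text{if \eqref{series} converges},\\
\HH^f(S)&\text{if \eqref{series} diverges}.
\end{cases}
\]
\end{thm}

Theorem \ref{smeasure} is the case $h(\rho)=\rho^{s-\delta}$. The case $h=1$ is Theorem \ref{Leb}, now on $S$. For $f(\rho)=\rho^\delta\log^\gamma(1/\rho)$, $\gamma>0$, the terms in Theorem \ref{Leb} get multiplied by $\log^\gamma(t\Psi(t))$.

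The number $\eta$ that we obtain is small, and we do not determine its best value. It cannot be dispensed with, because arithmetic takes over in small dimensions. To show this take $m=1$ and equal weights, so that \eqref{system} concerns values of integer polynomials, and put
\[
V_n(\psi):=\{\xi\in\R:(\xi,\xi^2,\dots,\xi^n)\notin D(\psi)\}.
\]

\begin{thm}\label{veronese}
Let $n\ge2$ and $0<s\le1/(n+1)$. Then $\HH^s(V_n(\psi))$ is $0$ or $\infty$ according as
\[
\sum_N N\left(\frac1{N^{n+1}\Psi(N^n)}\right)^s
\]
converges or diverges. The divergence statement holds for all $0<s<1$.
\end{thm}

For $n=1$ this is the series of Theorem \ref{HKWW}. We get $\hdim V_n(\psi)\ge2/(n+1+n\tau)$, with equality for $\tau>1+1/n$. In particular \eqref{dim} fails on the parabola for $\tau>1/6$.

\subsection{Lattices and improving Dirichlet's theorem}

Let $X=\SL_d(\R)/\SL_d(\Z)$ be the space of unimodular lattices, with Haar probability measure $\mu$. Put
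\[
g_t=\operatorname{diag}(t^{\alpha_1},\dots,t^{\alpha_m},t^{-\beta_1},\dots,t^{-\beta_n}),\qquad
u(A)=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},\qquad \Lambda_A=u(A)\Z^d .
\]
Conjugation by $g_t$ multiplies $A_{ik}$ by $t^{\alpha_i+\beta_k}$. For $t\ge1$ this is at most $t^a$, with equality for the entry $A_{1n}$. Let $K_r$ be the set of lattices with no non-zero vector of norm less than $1-r$. Write $r(t)=1-t\psi(t)\asymp1/\Psi(t)$, and let $\omega$ be the smallest weight. The next lemma is a form of Dani's correspondence; compare \cite{KW,KSY}.

\begin{lem}\label{dani}
Let $t$ be large.
\begin{itemize}
\item[\rm(i)] If \eqref{system} is insoluble at $t$, then $g_t\Lambda_A\in K_{r(t)}$.
\item[\rm(ii)] If $g_t\Lambda_A\in K_{\omega r(t)/2}$, then \eqref{system} is insoluble at $t'=(1-r(t)/2)t$.
\end{itemize}
\end{lem}

\begin{proof}
Write $r=r(t)$. Part (i) follows from $(1-r)t^{-\alpha_i}\le\psi(t)^{\alpha_i}<1$. For (ii), note that $t\psi(t')\le(1-r)/(1-r/2)\le1-r/2$. So a solution at $t'$ would give a non-zero vector of $g_t\Lambda_A$ of norm less than $(1-r/2)^\omega\le1-\omega r/2$.
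\end{proof}

A \emph{test function} is a smooth function $F:X\to\R$ that is constant outside a compact set. We write $\|F\|_l$ for its $C^l$ norm, defined by Lie derivatives. A probability measure $\sigma$ with compact support $S$ in the space of $m\times n$ matrices is \emph{admissible of dimension $\delta$} if there are $0<\theta<\min(1,a)$ and $l\ge1$ such that the following hold.
\begin{itemize}
\item[(H$_1$)] $\sigma(B)\asymp\rho^\delta$ for every ball $B$ of radius $\rho\le1$ centred in $S$.
\item[(H$_2$)] For such $B$, and for $|c_1|,\dots,|c_{n-1}|\le\theta$, $y\in\R$ and $\zeta>0$,
\[
\sigma\Big\{A\in B:\ \Big|A_{1n}+\sum_{k<n}c_kA_{1k}-y\Big|<\zeta\rho\Big\}\ll\zeta^\theta\rho^\delta .
\]
\item[(H$_3$)] For $1\le R\le t^\theta$ there is a finite partition $\mathcal P(t,R)$ of $S$, up to null sets, into cells of diameter $O(Rt^{-a})$, such that for all test functions $F$
\[
\sum_{P\in\mathcal P(t,R)}\Big|\int_PF(g_t\Lambda_A)\,d\sigma(A)-\sigma(P)\mu(F)\Big|\ll R^{-\theta}\|F\|_l .
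\]
\end{itemize}

\begin{thm}\label{general}
The conclusion of Theorem \ref{main} holds for the support $S$ of every admissible measure of dimension $\delta$.
\end{thm}

Theorem \ref{main} follows from this and Proposition \ref{examples} below.

In \S\ref{prelim} we describe the lattices in $K_r$ and verify admissibility in cases (a)--(c). The divergence and convergence cases of Theorem \ref{general} are proved in \S\ref{div} and \S\ref{conv}. Theorem \ref{veronese} is proved in \S\ref{ver}, and \S\ref{final} lists what is left open.

\section{Preliminaries and auxiliary results}\label{prelim}

\subsection{Hausdorff measure and dimension}

A \emph{dimension function} is a continuous increasing $f:\R_+\to\R_+$ with $f(\rho)\to0$ as $\rho\to0$. The measure $\HH^f(E)$ is the limit, as $\rho\to0$, of the infimum of $\sum f(\operatorname{diam}B_i)$ over countable covers of $E$ by balls of diameter at most $\rho$. We use two standard facts; see \cite{Fa}. The Hausdorff--Cantelli lemma says that $\HH^f(\limsup B_i)=0$ if $\sum f(\operatorname{diam}B_i)<\infty$. The mass distribution principle says that $\HH^f(E)\ge1/C$ if $E$ carries a probability measure giving mass at most $Cf(\operatorname{diam}B)$ to every small ball $B$.

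We may assume that \eqref{close} holds for all $\rho$, and that $\eta\le1/4$. For $r\le1/e$ put
\[
v(r)=r^\kappa\log^{\lambda-1}(1/r),\qquad \Phi(r,\rho)=v(r)\int_r^1h(z\rho)\frac{dz}z,\qquad \rho_j=e^{-aj}.
\]
Let $r'\le r$ and $\rho'\le\rho$. By \eqref{close}, the integral over $[r',r]$ is at most $\log(r/r')(r/r')^\eta h(r\rho)$, and $h(r\rho)$ is at most a constant times the integral over $[r,1]$. Since $\kappa\ge1$, this gives
\begin{equation}\label{Phi}
(r'/r)^\kappa\,\Phi(r,\rho)\le\Phi(r',\rho')\ll(r'/r)^{1/2}(\rho/\rho')^\eta\,\Phi(r,\rho).
\end{equation}
In particular, \eqref{series} converges if and only if $\sum_j\Phi(r(e^j),\rho_j)$ does.

\subsection{Lattices that almost tile by cubes}

In this subsection $r$ is small. By Haj\'os's theorem \cite{Ha}, each lattice in $K_0$ is, after a permutation of the coordinates, of the form $w\Z^d$ with $w$ upper triangular and unipotent. We need a stable version. The upper bound for $\mu(K_r)$ in \cite{KSY} also starts from Haj\'os's theorem and compactness; we give a short direct proof of the statement that we use.

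\begin{lem}\label{hajos}
Every $\Lambda\in K_r$ equals $b\Z^d$ for some $b\in\SL_d(\R)$ with
\[
b_{ii}=1+O(r),\qquad |b_{ij}|\le1,\qquad b_{ij}b_{ji}=O(r)\qquad(i\ne j).
\]
\end{lem}

\begin{proof}
Put $\ell=1-r$. The cubes $y+(0,\ell)^d$, $y\in\Lambda$, are disjoint, and leave uncovered a volume at most $dr$ in $\R^d/\Lambda$. Suppose that $y\in\Lambda$ has $0<y_j\le3/2$ and $|y_k|<\ell$ for all $k\ne j$. Then $y_j\ge\ell$, and we claim that
\begin{equation}\label{gap}
(y_j-\ell)\prod_{k\ne j}(\ell-|y_k|)\le dr .
\end{equation}
The left side is the volume of the box lying between the facing sides of the cubes at $0$ and at $y$. This box has thickness less than $\ell$ in direction $e_j$, so a third cube meeting it would meet one of the first two. It is therefore uncovered. Its sides are at most $\ell$, so it injects into $\R^d/\Lambda$. This proves \eqref{gap}.

The sets $K_r$ are compact and decrease to $K_0$. So it suffices to fix an upper triangular unipotent $w$ with off-diagonal entries in $[-\frac12,\frac12]$, and to treat $\Lambda=b\Z^d$ with $b$ sufficiently close to $w$. Constants may depend on $w$.

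Write $k\prec j$ if there is a chain $k=k_0<\dots<k_p=j$, $p\ge1$, with all $w_{k_ik_{i+1}}\ne0$. Let $Z_j$ be the finite set of $x\in e_j+\sum_{k\prec j}\Z e_k$ such that $|(wx)_k|<1$ for all $k\ne j$. By \eqref{gap},
\begin{equation}\label{Zj}
(bx)_j=1+O(r)\qquad(x\in Z_j).
\end{equation}
Taking $x=e_j$ gives $b_{jj}=1+O(r)$. If $x\in Z_j$, $k\prec j$ and $(wx)_k\ne0$, then there is $x'\in Z_j$ with
\begin{equation}\label{flip}
x'-x\in\pm e_k+\sum_{k'\prec k}\Z e_{k'} .
\end{equation}
Indeed, choose the sign so that coordinate $k$ stays in $(-1,1)$, and then reduce the coordinates $k'\prec k$ in decreasing order.

For every $k\prec j$ some $x\in Z_j$ has $(wx)_k\ne0$. We prove this by downward induction on $k$. Let $p>k$ be least such that $w_{kp}\ne0$ and either $p=j$ or $p\prec j$. If $p=j$, take $x=e_j$. Otherwise take $x$ with $(wx)_p\ne0$, and form $x'$ by \eqref{flip} at the index $p$. By minimality of $p$ we have $(wx')_k-(wx)_k\in\pm w_{kp}+\Z$. This is non-zero, so $x$ or $x'$ will do. Now \eqref{Zj}, \eqref{flip} and upward induction on $k$ give
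\begin{equation}\label{lower}
b_{jk}=O(r)\qquad(k\prec j).
\end{equation}

It remains to bound $b_{ij}b_{ji}$ when $i<j$ and $i\not\prec j$. We may assume that $|b_{ij}|$ exceeds a large multiple of $r$. Let $\varsigma$ be its sign, and let $I=\{k:k\prec i\text{ and }k\prec j\}$. Choose $x\in e_j-\varsigma e_i+\sum_{k\in I}\Z e_k$ with $|(wx)_k|\le\frac12$ for $k\in I$. The same bound holds for $k\notin I\cup\{i,j\}$, since then $(wx)_k=w_{kj}-\varsigma w_{ki}$ and at most one of these two terms is non-zero. By \eqref{lower}, the vector $y=bx$ satisfies
\[
|y_i|=1-|b_{ij}|+O(r),\qquad y_j=1-\varsigma b_{ji}+O(r),\qquad |y_k|\le\tfrac23\quad(k\ne i,j).
\]
Thus \eqref{gap} gives $0\le(y_j-\ell)|b_{ij}|\ll r$, and so $b_{ij}b_{ji}=O(r)$.
\end{proof}

We sort these lattices by a width $z\in[r,\sqrt r]$. Let $W_C(r,z)$ be the set of lattices $g_s^{-1}b\Z^d$ with $1\le s\le e$, $b\in\SL_d(\R)$ and
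\begin{equation}\label{W}
|b_{ii}-1|\le Cr,\quad |b_{ij}|\le Cr/z,\quad |b_{ij}b_{ji}|\le Cr\quad(i\ne j),\qquad \min_{i\ne j}|b_{ij}|\le Cz .
\end{equation}
Let $\OO(\rho)$ be the open $\rho$-ball about the identity of $\SL_d(\R)$, for a right-invariant Riemannian metric.

\begin{lem}\label{outer}
\begin{itemize}
\item[\rm(i)] For some $C$, the sets $W_C(r,z)$ with dyadic $z\in[r,\sqrt r]$ cover $\bigcup_{1\le s\le e}g_s^{-1}K_r$.
\item[\rm(ii)] For every $C$ there is $C'$ such that $W_{C'}(r,z)$ contains $\OO(r)W_C(r,z)$, and contains $u(V)W_C(r,z)$ whenever $\|V\|\le z$.
\item[\rm(iii)] $\mu(W_C(r,z))\ll_Cv(r)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In Lemma \ref{hajos} let $M=\max_{i\ne j}|b_{ij}|$, and take $z\asymp\min(r/M,\sqrt r)$.

(ii) Either operation changes the diagonal entries of $b$ by $O(r)$ and the other entries by $O(z)$. For $u(V)$, the first assertion holds because the change in $b_{ii}$ is a sum of terms $O(z)b_{ki}$ with $k\ne i$. The products $b_{ij}b_{ji}$ then change by $O(z\cdot r/z+z^2)=O(r)$.

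(iii) Haar measure on $\SL_d(\R)$ is a multiple of the cone measure induced by Lebesgue measure. Multiplying $b$ by a scalar in $[1,1+r]$ preserves \eqref{W} up to the value of $C$. In \eqref{W}, one pair $(b_{ij},b_{ji})$ lies in a region of area $O(r)$, and each other pair in a region of area $O(r\log\frac1r)$. So the matrices $b$ have Haar measure $O(r^{-1}r^dr^\lambda\log^{\lambda-1}\frac1r)=O(rv(r))$. After enlarging $C$, we need only $O(1/r)$ values of $s$.
\end{proof}

Next we construct subsets of comparable measure, following the pattern of \cite[Proposition 3.2]{KSY}. Fix a large constant $C_1$, and let $\mathcal Z(r)$ be the set of dyadic $z\in[C_1r,r^{0.7}]$. By \eqref{close},
\begin{equation}\label{sumz}
v(r)\sum_{z\in\mathcal Z(r)}h(z\rho)\asymp\Phi(r,\rho).
\end{equation}
Put $\xi_k=0.55+k/(100d)$. For $z\in\mathcal Z(r)$ let $\Omega(r,z)$ be the set of real matrices $b$ with
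\begin{gather*}
1\le b_{ii}\le1+r,\qquad r\le-b_{ij}b_{ji}\le2r\quad(i<j),\\
z\le b_{1d}\le2z,\qquad r^{\xi_{2j+1}}\le b_{ij}\le r^{\xi_{2j}}\quad(i<j,\ (i,j)\ne(1,d)).
\end{gather*}
Let $Y(r,z)$ consist of the lattices $(\det b)^{-1/d}g_s^{-1}b\Z^d$ with $b\in\Omega(r,z)$ and $1\le s\le1+1/C_1$. Let $Y^+(r,z)=\OO(r^2)Y(r,z)$, an open set.

\begin{lem}\label{inner}
\begin{itemize}
\item[\rm(i)] For some $C$, the set $Y^+(r,z)$ lies in both $W_C(r,z)$ and $\bigcup_{1\le s\le e}g_s^{-1}K_{Cr}$.
\item[\rm(ii)] $\mu(Y(r,z))\gg v(r)$.
\item[\rm(iii)] Each lattice in $Y^+(r,z)$ equals $c\Z^d$ with $c\in\SL_d(\R)$ and
\[
\|c\|\ll1,\qquad |c_{d1}|\asymp r/z,\qquad c_{1d}\ll z,\qquad c_{id}\ll\sqrt r\quad(i<d),\qquad c_{dd}\asymp1 .
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $b\in\Omega(r,z)$. Its entries above the diagonal are positive and at most $r^{0.55}$. Those below are negative and at least $r^{0.45}$ in size; apart from $b_{d1}$, they are $O(r^{0.4})$. In the expansion of $\det b$, a cycle of length at least three therefore contributes $O(r^{1.2})$ if it avoids $b_{d1}$. If it uses $b_{d1}$, it also uses two entries above the diagonal, and contributes $O(r^{1.1})$. Hence $\det b=1+O(r)$. This gives (iii) and the inclusion in $W_C(r,z)$.

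For the other inclusion it suffices to show that $\|bx\|\ge1$ for all non-zero $x\in\Z^d$. This is clear if $\|x\|\ge2$, as $b$ is close to the identity, and also if $x=\pm e_i$. Otherwise $x\in\{0,\pm1\}^d$; let $i<j$ be the two smallest indices in its support. Then
\[
x_i(bx)_i\ge1+x_ix_jb_{ij}-\sum_{k>j}b_{ik},\qquad
x_j(bx)_j\ge1+x_ix_jb_{ji}-\sum_{k>j}b_{jk}.
\]
The two sums are less than $b_{ij}$ and $|b_{ji}|$ respectively. Since $b_{ij}$ and $b_{ji}$ have opposite signs, one of the right sides is at least $1$.

Finally, $\Omega(r,z)$ has Lebesgue measure $\asymp r^{d+\lambda}\log^{\lambda-1}\frac1r$. As $\det b=1+O(r)$, its radial projection to $\SL_d(\R)$ has Haar measure $\gg rv(r)$. Looking at the $(1,1)$ entry, we find $\gg1/r$ disjoint translates of this projection by elements $g_s^{-1}$ with $1\le s\le1+1/C_1$. If $C_1$ is large they lie in a neighbourhood of the identity that injects into $X$. This proves (ii).
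\end{proof}

\subsection{Equidistribution and admissible measures}

We quote three theorems. In each, $F$ is a test function and $t\ge1$. The constants $c>0$ and $l$, and the implied constants, may depend on the weights and on the set or parametrised curve.

\begin{thm}\label{quoted}
\begin{itemize}
\item[\rm(i)] {\rm(Kleinbock \& Margulis \cite[Theorem 1.3]{KM12}; in this form \cite[Corollary 2.4]{BG}, see \cite[\S3.1]{SY}.)} For all weights,
\[
\int_{[0,1]^{mn}}F(g_t\Lambda_A)\,dA=\mu(F)+O(t^{-c}\|F\|_l).
\]
\item[\rm(ii)] {\rm(B\'enard, He \& Zhang \cite[Theorem 1.2]{BHZ}.)} Let $n=1$, with equal weights, and let $\sigma$ be the normalised Hausdorff measure on a set of type {\rm(b)}. For $x\in X$, with injectivity radius $\inj(x)$,
\[
\int F(g_tu(A)x)\,d\sigma(A)=\mu(F)+O\big(\inj(x)^{-1}t^{-c}\|F\|_l\big).
\]
\item[\rm(iii)] {\rm(Yang \cite[Corollary 1.6]{Ya}.)} Let $(m,n)=(2,1)$, with equal weights, and let $\varphi:[0,1]\to\R^2$ be smooth with $\det(\varphi',\varphi'')$ nowhere zero. Then
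\[
\int_0^1F(g_t\Lambda_{\varphi(y)})\,dy=\mu(F)+O(t^{-c}\|F\|_l).
\]
\end{itemize}
\end{thm}

We also use the decay of matrix coefficients \cite[\S3]{KM99}: if $\mu(F)=0$ and $g\in\SL_d(\R)$, then $\int F(gx)F(x)\,d\mu(x)\ll\|g\|^{-c}\|F\|_l^2$. The next lemma passes from global equidistribution to (H$_3$) by averaging along a unipotent direction, as in \cite{Ve}.

\begin{lem}\label{local}
Let $\varphi$ be a smooth embedding of $[0,1]^k$ into the $m\times n$ matrices, with $\partial_1\varphi_{1n}$ nowhere zero. Suppose that
\begin{equation}\label{weighted}
\int\chi(y)\big(F(g_t\Lambda_{\varphi(y)})-\mu(F)\big)\,dy\ll t^{-c}\|\chi\|_{C^l}\|F\|_l
\end{equation}
for all smooth $\chi$ on $[0,1]^k$. Then the image of Lebesgue measure under $\varphi$ is admissible of dimension $k$. If $\partial_1\varphi$ is constant, the case $\chi=1$ of \eqref{weighted} suffices.
\end{lem}

\begin{proof}
Property (H$_1$) is clear, and (H$_2$) follows by integrating in $y_1$ first. For (H$_3$), take as cells the images of the cubes of a grid of mesh $\asymp Rt^{-a}$. Assume $\mu(F)=0$ and $\|F\|_l=1$, and put
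\[
T=\sqrt R,\qquad V(y)=\big(t^{\alpha_i+\beta_j-a}\,\partial_1\varphi_{ij}(y)\big)_{i,j},\qquad F_V(x)=\frac1T\int_0^TF(u(\zeta V)x)\,d\zeta .
\]
Then $\|V(y)\|\asymp1$, and $V$ is Lipschitz uniformly in $t$. Extend $\varphi$ smoothly beyond the cube. For $0\le\zeta\le T$,
\[
g_t\Lambda_{\varphi(y+\zeta t^{-a}e_1)}=u\big(\zeta V(y)+O(T^2t^{-a})\big)\,g_t\Lambda_{\varphi(y)} .
\]
The shift by $\zeta t^{-a}e_1$ alters a proportion $O(1/T)$ of each grid cube. So the sum in (H$_3$) is
\[
\ll T^{-1}+T^2t^{-a}+\int\big|F_{V(y)}(g_t\Lambda_{\varphi(y)})\big|\,dy .
\]
Take a smooth partition of unity $(\chi_i)$ at scale $T^{-2}$, and replace $V(y)$ by one of its values $V_i$ on each $\supp\chi_i$. This costs $O(1/T)$, and is unnecessary if $V$ is constant. We have $\|F_{V_i}^2\|_l\ll T^{2l}$, and $\mu(F_{V_i}^2)\ll T^{-c}$ by decay of matrix coefficients (we may take $c<1$). By \eqref{weighted},
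\[
\sum_i\int\chi_i(y)F_{V_i}^2(g_t\Lambda_{\varphi(y)})\,dy\ll T^{-c}+T^{2k+4l}t^{-c}.
\]
The Cauchy--Schwarz inequality now gives (H$_3$), if $\theta$ is small enough.
\end{proof}

\begin{pro}\label{examples}
Sets of types {\rm(a)} and {\rm(b)} are supports of admissible measures. A set of type {\rm(c)} is a finite union of arcs, each of which is such a support after a permutation of the coordinates.
\end{pro}

\begin{proof}
Type (a) follows from Theorem \ref{quoted}(i) and Lemma \ref{local}. For the other types, note that passing to the dual lattice, followed by a signed permutation of the coordinates, takes $g_t\Lambda_A$ to the corresponding lattice for the transpose of $A$. This map preserves $\mu$, and preserves $\|\cdot\|_l$ up to constants. So it is enough to check (H$_3$), or \eqref{weighted}, for columns.

In case (c), cut the curve into finitely many arcs, on each of which one coordinate has non-zero derivative. Reparametrising an arc, we see that Theorem \ref{quoted}(iii) holds with any smooth positive density $\chi$, with constants depending on $\chi$. By linearity it holds for all smooth $\chi$. Thus the Fr\'echet space $C^\infty[0,1]$ is the union over $l\ge1$ of the sets of $\chi$ for which the left side of \eqref{weighted} is at most $lt^{-1/l}\|F\|_l$ in size, for all $t$ and $F$. These sets are closed, convex and symmetric. By Baire's theorem one of them is a neighbourhood of $0$. This gives \eqref{weighted}, and Lemma \ref{local} applies.

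In case (b), property (H$_1$) is classical, and (H$_2$) is contained in \cite[Theorem 2.3]{KLW}. For (H$_3$), partition $S$ into cylinders $\phi(S)$, where $\phi(y)=\varrho Oy+y_0$ is a composition of the defining similarities, $O$ is orthogonal and $\varrho\asymp Rt^{-a}$. Put $t_\phi=\varrho^{-1/a}$ and $k=\operatorname{diag}(O,1)$. Then
\[
g_t\Lambda_{\phi(y)}=k\,g_{t/t_\phi}u(y)x_\phi,\qquad x_\phi=k^{-1}g_{t_\phi}\Lambda_{y_0},\qquad t/t_\phi\asymp R^{1/a}.
\]
By Theorem \ref{quoted}(ii), the cylinders with $\inj(x_\phi)\ge R^{-c/2a}$ contribute $O(R^{-c/2a}\|F\|_l)$ to the sum. For $A$ in any other cylinder we have $\inj(g_{t'}\Lambda_A)\ll R^{-c/2a}$, where $t'=tR^{-1/a}$. This region of $X$ has a majorant that is a test function of norm $O(1)$ and mean $O(R^{-c'})$, for some $c'>0$. By Theorem \ref{quoted}(ii) with $x=\Z^d$, those cylinders have total measure $O(R^{-c'}+t'^{-c})$. This proves (H$_3$).
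\end{proof}

From now until the end of \S\ref{conv}, fix an admissible measure $\sigma$. All balls are closed and centred in $S$. Put
\begin{equation}\label{constants}
L=\frac{2l+2\kappa+2}\theta,\qquad \varepsilon=\frac\theta L,\qquad \eta=\frac{\theta}{8(L+2)},\qquad x_j(A)=g_{e^j}\Lambda_A .
\end{equation}
Since $a\le2$, \eqref{Phi} gives
\begin{equation}\label{tiny}
\Phi(r,\rho_j)\ll e^{-\varepsilon j/4}\qquad\text{for }r\le e^{-\varepsilon j}.
\end{equation}

\begin{lem}\label{upper}
Let $B$ be a ball. For all large $j$, all small $r\ge e^{-\varepsilon j}$ and all $z\in[r,\sqrt r]$,
\[
\sigma\{A\in B:x_j(A)\in W_C(r,z)\}\ll_Cv(r)\sigma(B).
\]
\end{lem}

\begin{proof}
By Lemma \ref{outer}, convolution at scale $r$ gives a majorant $F$ of $W_C(r,z)$ with $\mu(F)\ll v(r)$ and $\|F\|_l\ll r^{-l}$. Apply (H$_3$) with $t=e^j$ and $R=t^\theta$. For large $j$ the cells meeting $B$ have total measure $O(\sigma(B))$. The error is $O(e^{-\theta^2j}r^{-l})=o(v(r))$.
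\end{proof}

\section{Proof of Theorem \ref{general}: the divergence case}\label{div}

Put $r_j=c_0\,r(e^{j+1})$ with $c_0>0$ small, and $\Phi_j=\Phi(r_j,\rho_j)$. Only large $j$ are considered. The $r_j$ decrease to $0$, and $\sum\Phi_j=\infty$ by \eqref{Phi}. Define relatively open subsets of $S$ by
\[
E_{j,z}=\{A\in S:x_j(A)\in Y^+(r_j,z)\},\qquad E_j=\bigcup_{z\in\mathcal Z(r_j)}E_{j,z},\qquad G_N=\bigcup_{j\ge N}E_j .
\]
By Lemmas \ref{dani}(ii) and \ref{inner}(i), $\bigcap_NG_N\subset D(\psi)^c$. We shall spread a measure over $G_N$. The first lemma says that $E_j$ is locally thin.

\begin{lem}\label{thin}
A ball $B$ of radius $\rho\le\rho_j$ meets $E_{j,z}$ for $O(1)$ values of $z$, and
\[
\sigma(B\cap E_{j,z})\ll\rho^\delta\min(1,z\rho_j/\rho)^\theta .
\]
\end{lem}

\begin{proof}
Let $t=e^j$. For $A\in B\cap E_{j,z}$ there is $\gamma\in\SL_d(\Z)$ such that $c=g_tu(A)\gamma$ is as in Lemma \ref{inner}(iii). If $A',\gamma',c'$ is another such triple, for any $z'$, then $\gamma^{-1}\gamma'=c^{-1}g_tu(A-A')g_t^{-1}c'$ is bounded. So only $O(1)$ matrices $\gamma$ occur. The entry $c_{d1}$ does not depend on $A$ and has size $\asymp r_j/z$, so each $\gamma$ allows $O(1)$ values of $z$. Moreover
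\[
c_{1d}=t^{\alpha_1}\Big(\gamma_{1d}+\sum_{k\le n}A_{1k}\gamma_{m+k,d}\Big)\ll z,
\]
where $\gamma_{dd}\asymp t^{\beta_n}$ and $\gamma_{m+k,d}\ll\sqrt{r_j}\,t^{\beta_n}$ for $k<n$. Thus each $\gamma$ confines $A$ to a slab of width $O(z\rho_j)$, to which (H$_2$) applies.
\end{proof}

The second lemma says that visits to the targets are far apart in time. This idea is due to Str\"ombergsson \& Yu \cite{SY}.

\begin{lem}\label{apart}
Let $i<j$. If a ball of radius at most $\rho_j$ meets both $E_i$ and $E_j$, then either $j-i\ll1$ or $j-i\ge\frac12\log(1/r_i)-O(1)$.
\end{lem}

\begin{proof}
Let $A\in E_i$ and $A'\in E_j$ lie in the ball. Then $x_j(A)=u(O(1))x_j(A')$, so all non-zero vectors of $x_j(A)$ have norm $\gg1$. On the other hand, apply $g_{e^{j-i}}$ to the last column of the basis of $x_i(A)$ given by Lemma \ref{inner}(iii). The result is a non-zero vector of $x_j(A)$ of norm $O\big(e^{j-i}\sqrt{r_i}+e^{-\omega(j-i)}\big)$.
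\end{proof}

Put $R_j=r_j^{-L}$. Say that $i<j$ is \emph{near} $j$ if $\rho_i/\rho_j\le r_j^{-L-2}$. Call $j$ \emph{regular} if $r_j\ge e^{-\varepsilon j}$, and $r_i\le\sqrt{r_j}$ for every $i$ near $j$.

\begin{lem}\label{regular}
The sum of $\Phi_j$ over regular $j$ diverges.
\end{lem}

\begin{proof}
By \eqref{tiny}, the indices with $r_j<e^{-\varepsilon j}$ contribute a finite amount. For any other irregular $j$ there is $i$ near $j$ with $r_i>\sqrt{r_j}$. By \eqref{Phi} and \eqref{constants},
\[
\Phi_j\ll r_j^{1/4-(L+2)\eta}\,\Phi_i\le r_j^{1/8}\,\Phi_i\le r_j^{1/16}e^{-c(j-i)}\,\Phi_i,\qquad c=\frac a{16(L+2)} .
\]
Since $r_j\to0$, the sum over irregular $j\le N$ is $o\big(\sum_{j\le N}\Phi_j\big)$.
\end{proof}

\begin{pro}\label{frostman}
Let $B_0$ be a ball of radius $\varrho\le1$, and let $N$ be given. There is a measure $\nu$, supported on a compact subset of $G_N\cap B_0$ and with bounded density with respect to $\sigma$, such that
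\[
\nu(B_0)\gg f(\varrho),\qquad\text{and}\qquad\nu(B)\ll f(\rho)\ \text{ for every ball $B$ of radius }\rho .
\]
The implied constants do not depend on $B_0$ or $N$.
\end{pro}

\begin{proof}
Let $c_1>0$ be a small constant. By Lemma \ref{regular} we can choose a finite set $J$ of regular indices, all as large as we please, and numbers $w_j\in(0,1]$ such that
\begin{equation}\label{budget}
\sum_{j\in J}w_j\Phi_j=c_1h(\varrho),
\end{equation}
with $w_j=1$ except possibly for the largest $j$. For $z\in\mathcal Z(r_j)$, convolution gives a test function $0\le F_{j,z}\le1$ that equals $1$ on $Y(r_j,z)$, is compactly supported in $Y^+(r_j,z)$, and has $\|F_{j,z}\|_l\ll r_j^{-2l}$. By Lemmas \ref{outer} and \ref{inner}, $\mu(F_{j,z})\asymp v(r_j)$.

For $j\in J$ we have $R_j\le e^{\theta j}$. Call a cell $P\in\mathcal P(e^j,R_j)$ \emph{good} if
\begin{itemize}
\item[(1)] $P\subset B_0$;
\item[(2)] $\int_PF_{j,z}(x_j(A))\,d\sigma$ is within a factor $2$ of $\sigma(P)\mu(F_{j,z})$ for every $z\in\mathcal Z(r_j)$;
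\item[(3)] $\operatorname{dist}(P,E_i)>2\rho_j$ for every $i\in J$ with $i<j$ that is not near $j$.
\end{itemize}
The cells satisfying (1) have total measure $\gg\sigma(B_0)$. By (H$_3$), those failing (2) have total measure $O\big(r_j^{\theta L-2l-\kappa}\log(1/r_j)\big)$, which tends to $0$. A cell failing (3) for $i$ lies within distance $O(R_j\rho_j)=O(r_j^2\rho_i)$ of $E_i$. So by Lemmas \ref{outer}(ii) and \ref{inner}(i), the map $x_i$ sends it into $\bigcup_zW_C(r_i,z)$. By Lemma \ref{upper}, such cells inside $B_0$ have total measure
\[
\ll\sigma(B_0)\sum_{i\in J,\ i<j}v(r_i)\log\frac1{r_i}\le\sigma(B_0)\sum_{i\in J,\ i<j}\frac{\Phi_i}{h(\varrho)}\le c_1\sigma(B_0).
\]
Hence, if $c_1$ is small, the union $U_j$ of the good cells has $\sigma(U_j)\asymp\sigma(B_0)$. Define
\[
\nu=\sum_{j\in J}\nu_j,\qquad d\nu_j(A)=w_j\mathbf 1_{U_j}(A)\sum_{z\in\mathcal Z(r_j)}h(z\rho_j)F_{j,z}(x_j(A))\,d\sigma(A).
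\]
By (2) and \eqref{sumz},
\begin{equation}\label{cellmass}
\nu_j(P)\asymp w_j\Phi_j\sigma(P)\qquad\text{for each good cell }P .
\end{equation}
With \eqref{budget} this gives $\nu(B_0)\asymp f(\varrho)$. It remains to bound $\nu(B)$ when $B$ has radius $\rho\le\varrho$. We split $J$ into three ranges.

\smallskip
\emph{Range 1: $R_j\rho_j\le\rho$.} The cells meeting $B$ lie in a ball of radius $O(\rho)$. By \eqref{cellmass} and \eqref{budget}, these indices contribute $\ll h(\varrho)\rho^\delta\le f(\rho)$.

\smallskip
\emph{Range 2: $\rho_j<\rho<R_j\rho_j$.} Cover $B\cap S$ by $O((\rho/\rho_j)^\delta)$ balls of radius $\rho_j$ and apply Lemma \ref{thin}. For $z\in\mathcal Z(r_j)$ we have $z^\theta\le r_j^{\theta/2}$ and $h(z\rho_j)\le r_j^{-(L+1)\eta}h(\rho)$. Therefore
\[
\nu_j(B)\ll r_j^{\theta/4}f(\rho)\le(\rho_j/\rho)^{\theta/4L}f(\rho).
\]
These bounds form a geometric series with sum $O(f(\rho))$.

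\smallskip
\emph{Range 3: $\rho\le\rho_j$.} By \eqref{close}, $h(z\rho_j)\le\max(1,\rho/z\rho_j)^\eta h(\rho)$. Since $\eta\le\theta$, Lemma \ref{thin} gives $\nu_j(B)\ll f(\rho)$. So it suffices to show that $\nu_j(B)>0$ for only $O(1)$ indices in this range. Let $j$ be the largest of them. By (3), every other one, say $i$, is near $j$. Thus they all lie in an interval of length $O(\log(1/r_j))$, and they satisfy $r_i\le\sqrt{r_j}$ because $j$ is regular. By Lemma \ref{apart}, any two of them differ by $O(1)$ or by at least $\frac14\log(1/r_j)-O(1)$. Hence their number is bounded.
\end{proof}

We now finish the proof. This last step is of the kind used in mass transference principles \cite{BV,He1}.

Suppose first that $h$ is bounded, so that $\HH^f$ restricted to $S$ is comparable to $\sigma$. In Proposition \ref{frostman} we then have $\nu(B)\ll\sigma(B)$ for all small balls, so $\nu\le C\sigma$ with $C$ independent of $B_0$. Thus $\sigma(G_N\cap B_0)\gg\sigma(B_0)$ for all $B_0$. By the density theorem $\sigma(G_N)=1$ for every $N$, as required.

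Suppose now that $h(\rho)\to\infty$ as $\rho\to0$, and fix $\epsilon>0$. We construct probability measures $\sigma_N$ with bounded densities and $\supp\sigma_N\subset G_N$, starting from $\sigma_0=\sigma$ and $G_0=S$. Suppose that $\sigma_{N-1}\le D\sigma$. Choose $\varrho_N\le\varrho_{N-1}/10$, where $\varrho_0=1$, so small that $h(\varrho_N)\ge D/\epsilon$ and that every point of $S$ within $3\varrho_N$ of $\supp\sigma_{N-1}$ lies in $G_{N-1}$. Partition $\supp\sigma_{N-1}$ into Borel sets $P_i\subset B_i$, where the $B_i$ are balls of radius $\varrho_N$ with $\varrho_N$-separated centres. Let $\nu^{(i)}$ be the measure given by Proposition \ref{frostman} for $B_i$ and $N$, normalised to have mass one. Put
\[
\sigma_N=\sum_i\sigma_{N-1}(P_i)\,\nu^{(i)} .
\]
A ball $B$ of radius $\rho\le4\varrho_N$ meets $O(1)$ of the $B_i$, so
\begin{equation}\label{stage}
\sigma_N(B)\ll D\varrho_N^\delta\,\frac{f(\rho)}{f(\varrho_N)}\le\epsilon f(\rho).
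\end{equation}
Step $N$ moves mass by at most $2\varrho_N$. Hence $\sigma_N$ converges weakly to a probability measure $\sigma_\infty$, which is obtained from $\sigma_N$ by moving mass less than $3\varrho_{N+1}$. In particular $\supp\sigma_\infty\subset\bigcap_NG_N$. If $B$ has radius $\rho\in[\varrho_{N+1},\varrho_N]$, then \eqref{stage} gives $\sigma_\infty(B)\ll\epsilon f(4\rho)\ll\epsilon f(\rho)$. By the mass distribution principle $\HH^f(D(\psi)^c\cap S)\gg1/\epsilon$. Letting $\epsilon\to0$ completes the divergence case.

\section{Proof of Theorem \ref{general}: the convergence case}\label{conv}

This time put $r_j=\max(r(e^j),e^{-\varepsilon j})$. By \eqref{tiny}, $\sum_j\Phi(r_j,\rho_j)<\infty$. For dyadic $z\in[r_j,\sqrt{r_j}]$ let
\[
H_{j,z}=\{A\in S:x_j(A)\in W_C(r_j,z)\},
\]
with $C$ as in Lemma \ref{outer}(i). By that lemma and Lemma \ref{dani}(i), each point of $D(\psi)^c\cap S$ lies in $\bigcup_zH_{j,z}$ for infinitely many $j$.

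Take a maximal $z\rho_j$-separated subset of $H_{j,z}$. The balls of radius $z\rho_j/3$ about its points are disjoint. By Lemma \ref{outer}(ii), the map $x_j$ sends them into $W_{C'}(r_j,z)$. So by Lemma \ref{upper} and (H$_1$) the subset has $O\big(v(r_j)(z\rho_j)^{-\delta}\big)$ points. The balls of radius $z\rho_j$ about these points cover $H_{j,z}$. The sum of $f(\operatorname{diam}B)$ over all these balls $B$, for all $j$ and $z$, is
\[
\ll\sum_jv(r_j)\sum_zh(z\rho_j)\ll\sum_j\Phi(r_j,\rho_j)<\infty .
\]
The Hausdorff--Cantelli lemma gives $\HH^f(D(\psi)^c\cap S)=0$. This proves Theorem \ref{general}, and with it Theorems \ref{main} and \ref{smeasure}.

\section{Proof of Theorem \ref{veronese}}\label{ver}

For a large integer $N$ write $T=N^n$ and $r=r(T)$, so that $\psi(T)=(1-r)/T$. We identify $(q_0,\dots,q_n)\in\Z^{n+1}$ with $P(x)=\sum q_kx^k$, and put $q=(q_1,\dots,q_n)$.

\subsection{The divergence case}

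Let $p/N\in[0,1]$ be a reduced fraction, and let $P$ have $0<\|q\|<N$. Its leading coefficient is not divisible by $N$, so $P(p/N)\ne0$, and therefore $|P(p/N)|\ge1/T$. Also $|P'|\le n^2N$ on $[0,1]$. Hence \eqref{system} is insoluble at $t=T$ for every $\xi\in[0,1]$ with
\[
\Big|\xi-\frac pN\Big|<\phi(N):=\frac{r(N^n)}{n^2N^{n+1}} .
\]
The function $\phi$ is decreasing. By Jarn\'ik's theorem \cite{Ja}, if $0<s<1$ and $\sum N\phi(N)^s=\infty$, then the set of $\xi\in[0,1]$ with infinitely many such approximations has infinite $\HH^s$-measure. This is the assertion.

\subsection{The convergence case}

Convergence and monotonicity give $N^2(N^{n+1}\Psi(T))^{-s}\to0$. Since $s\le1/(n+1)$, it follows that
\begin{equation}\label{rsmall}
r=o(N^{-n-1}).
\end{equation}
By symmetry we may restrict $\xi$ to a compact subinterval of $(0,\infty)$. Suppose that \eqref{system} is insoluble for $A=(\xi,\dots,\xi^n)$ at some large $t$, and put $N=\lceil t^{1/n}\rceil$. We first show that $\xi$ is close to a fraction with denominator $N$.

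Let $Q=\{0,\dots,N-1\}^n$. The $T$ points $Aq\bmod1$, $q\in Q$, include $0$, and their mutual distances are at least $\psi(t)\ge(1-r)/T$. List them as $0=\vartheta_0<\dots<\vartheta_{T-1}<1$. Then $|\vartheta_i-i/T|\le r$ for each $i$. In particular there are integers $y_k$ with $\xi^k=y_k/T+\epsilon_k$ and $|\epsilon_k|\le r$; we put $y_0=T$. For $q\in Q$ we have $\sum q_k\epsilon_k=o(1/T)$ by \eqref{rsmall}. So $Aq$ has index $i\equiv\sum q_ky_k\pmod T$ in the list, and $|\sum q_k\epsilon_k|\le r$. We conclude that
\begin{equation}\label{bij}
q\mapsto\sum_{k=1}^nq_ky_k\bmod T\ \text{ is a bijection }Q\to\Z/T\Z,\qquad\text{and}\qquad \epsilon_k\ll r/N .
\end{equation}

Following an idea of Davenport \& Schmidt \cite{DS69}, consider the matrix
\[
\begin{pmatrix}y_0&\cdots&y_{n-1}\\y_1&\cdots&y_n\end{pmatrix}.
\]
Its $2\times2$ minors are $O(T^2r/N)=o(N^{n-2})$. Suppose that it has rank two. Then $n\ge3$, and its integer kernel is a lattice of rank $n-2$ and covolume $o(N^{n-2})$. By Minkowski's theorem there is a non-zero integer vector of norm $o(N)$ with $\sum_{k=0}^{n-1}q_ky_k=0$. This contradicts the injectivity in \eqref{bij}. So the rank is one, and $y_k=T(p/N')^k$ for a reduced fraction $p/N'$. As $y_n$ is an integer, $N'^n$ divides $T$, and $T/N'^n$ divides every $y_k$. The surjectivity in \eqref{bij} forces $N'=N$. Thus $\xi-p/N=\epsilon_1\ll r/N$.

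We now sharpen this bound. Let $\varsigma=\pm1$ be the sign of $\epsilon_1$. By \eqref{bij} there is $P$ with $q\in Q$ and $P(p/N)=-\varsigma/T$. Then $q_np^n\equiv-\varsigma\pmod N$, so $1\le q_n<N$. Between $\xi$ and $p/N$ we have $P'>0$ and $q_n\ll P'\ll N$. So $P(\xi)-P(p/N)$ is $o(1/T)$, and its sign is opposite to that of $P(p/N)$. Since $|P(\xi)|\ge(1-r)/T$, we obtain
\begin{equation}\label{interval}
\Big|\xi-\frac pN\Big|\ll\frac r{N^{n+1}}\cdot\frac N{q_n} .
\end{equation}

The number of residues $p$ with a given value of $q_n$ is $\sum_\chi\chi(-\varsigma q_n)$, where $\chi$ runs over the $N^{o(1)}$ Dirichlet characters modulo $N$ of order dividing $n$. By the P\'olya--Vinogradov inequality, the number of $p\ll N$ with $q_n\le Y$ is therefore
\[
\ll Y+N^{o(1)}\min(Y,\sqrt N)\le Y+N^{1/4+o(1)}\sqrt Y .
\]
Summing over dyadic $Y$ and using $s\le1/3$, we get $\sum_p(N/q_n)^s\ll N$. So the $s$-th powers of the lengths of the intervals \eqref{interval}, for a given $N$, add up to $O\big(N(N^{n+1}\Psi(N^n))^{-s}\big)$. The Hausdorff--Cantelli lemma completes the proof.

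\section{Final comments and open problems}\label{final}

\subsection{}
On the parabola, Theorem \ref{smeasure} gives the dimension for small $\tau$ and Theorem \ref{veronese} gives it for $\tau>3/2$. The two formulae agree at $\tau=1/6$, which suggests the following.

\begin{prob}
Is $\hdim V_2(\psi)=\max(3-6\tau,\,2)/(3+2\tau)$ for $\psi(t)=(1-t^{-\tau})/t$ and every $\tau>0$?
\end{prob}

\subsection{}
We have not determined the Hausdorff measure of $D(\psi)^c$ for matrices when $s$ is far below $mn$. Formula \eqref{dim} does not persist there either. For instance, take $m=n=2$ and equal weights. If $x$ is non-improvable for the function $t\mapsto\psi(t^2)^{1/2}$, then $\left(\begin{smallmatrix}x&y\\0&x\end{smallmatrix}\right)\in D(\psi)^c$ for every $y$. So the dimension is at least one, whereas the right side of \eqref{dim} is negative for large $\tau$.

\begin{prob}
For given $m$, $n$ and weights, what is the largest $\eta$ for which Theorem \ref{smeasure} holds on $[0,1]^{mn}$?
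\end{prob}

\subsection{}
The only property of planar curves that we used is Theorem \ref{quoted}(iii). By Lemma \ref{local} and Theorem \ref{general}, the law of Theorem \ref{main} holds on any compact smooth manifold of matrices, with equal weights, on which Shah's equidistribution theorem holds in the polynomial form \eqref{weighted}. We have not verified that hypothesis for other nondegenerate manifolds.

\end{document}
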